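\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[margin=30mm]{geometry}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\AGL}{AGL}
\DeclareMathOperator{\meo}{meo}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Dav}{Dav}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\rk}{rk}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\begin{document}

\title[Noether numbers and Landau's function]{On Landau's function and the Noether numbers of symmetric groups and other finite groups}
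\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Noether number $\beta(G)$ of a finite group $G$ is the least degree in which the polynomial invariants of all its complex representations are generated. We determine the order of growth of this number for the symmetric and alternating groups of degree $n$: it is $e^{(1+o(1))(n\log n)^{1/2}}$. For all but finitely many alternating groups, this answers a question of Heged\H{u}s, Mar\'oti and Pyber. We also prove that the Noether number of an arbitrary finite group is at most quasi-polynomial in the largest Noether number of an abelian subgroup.
\end{abstract}
\maketitle

\section{Introduction}

In 1916, Emmy Noether~\cite{Noether} showed that, for a finite group $G$ and a finite-dimensional $\mathbb CG$-module $V$, the algebra $\mathbb C[V]^G$ is generated in degree at most $|G|$. The least integer that can replace $|G|$ here, for all $V$ at once, is the \emph{Noether number} $\beta(G)$. Schmid~\cite{Schmid} proved that $\beta(H)\le\beta(G)$ for $H\le G$. Hence $\beta(G)$ is at least the maximum element order $\meo(G)$, and by Landau's theorem~\cite{Landau}
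\[
\beta(\Sym(n))\ge\meo(\Sym(n))=e^{(1+o(1))(n\log n)^{1/2}}.
\]
The published upper bounds are much closer to the order of the group. Cziszter and Domokos~\cite{CD} classified the groups with $\beta(G)\ge|G|/2$. Heged\H{u}s, Mar\'oti and Pyber~\cite{HMP} proved that $\beta(T)\le|T|^{39/40}$ for the simple groups of Lie type and the sporadic groups. For $\Alt(n)$ their bound has the form $n!/c^n$, and we know of no better one in the literature. They close their paper by asking whether the truth lies near the lower bounds instead:
\begin{center}
\emph{Is $\beta(T)\le\meo(T)^2$ for a finite simple group $T$? Is $\beta(G)$, for a finite group $G$, at most a fixed power of the largest Noether number of an abelian subgroup?}
\end{center}
Our main result answers the first question for the alternating groups of large degree, and replaces the exponent $2$ by the best possible $1+o(1)$.

\begin{theorem}\label{sym}
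If $G$ is $\Sym(n)$ or $\Alt(n)$, then
\[
\beta(G)=e^{(1+o(1))(n\log n)^{1/2}}=\meo(G)^{1+o(1)}.
\]
\end{theorem}

It follows that $\beta(G)\le e^{(1+o(1))(n\log n)^{1/2}}$ for every permutation group $G$ of degree $n$. On the way to Theorem~\ref{sym} we obtain an estimate for all finite groups.

\begin{theorem}\label{general}
There is an absolute constant $c$ such that every finite group $G$ of order at least $16$ satisfies
\[
\beta(G)\le(\meo(G)\log|G|)^{c(\log\log|G|)^8}.
\]
\end{theorem}

This gives a quasi-polynomial form of the bound proposed in the second question, in which the order of $G$ no longer appears.

\begin{corollary}\label{abelian}
There is an absolute constant $c$ such that, if $G$ is a finite group and $a$ is the largest Noether number of an abelian subgroup of $G$, then $a\le\beta(G)\le e^{c(\log a)^9}$.
\end{corollary}

\begin{remark}
We do not settle the first question for groups of Lie type, nor the second question in its polynomial form. Our arguments use Hermitian inner products and are confined to characteristic zero, whereas~\cite{HMP} allows any characteristic not dividing $|G|$. They also depend on the classification of the finite simple groups.
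\end{remark}

\subsection{Comments on the proofs}
Our proofs have points in common with the work of Guest, Morris, Praeger and Spiga~\cite{GMPS} on element orders. They compare $\meo(\Aut(T))$ with the minimal degree $m(T)$ of a faithful permutation representation of a simple group $T$, treat the alternating groups separately by Landau's theorem, and reach other groups through their socles. For $T$ of Lie type, each of $\meo(T)$ and $m(T)$ is bounded by a fixed power of the other. So an argument whose cost is polynomial in the minimal degree also has cost polynomial in the maximum element order. In a similar way, $\meo(G)$ comes to control the socle in Theorem~\ref{general}. In Theorem~\ref{sym} we use the finer comparison~\cite[Theorem~1.1]{GMPS} to show that, among the small primitive groups, only those built from $\AGL_1(p)$ and $\PSL_2(p)$ affect the leading term.

The new ingredient is a way of passing from a group to a much smaller section without paying for the index. Near a point at which a form attains its norm, averaging over $G$ is almost the same as averaging over the subgroup generated by the elements that nearly fix that point (Proposition~\ref{peak}). A second, algebraic, step either forces this subgroup to be small or allows us to factor out a large subgroup (Proposition~\ref{reduction}). Its use of a gap in an exponent sequence goes back to G\"obel~\cite{Goebel}; see also~\cite{CD}. Our treatment of permutation groups owes much to Babai and Seress~\cite{BS}, who proved the analogue of Theorem~\ref{sym} for the largest diameter of a permutation group of degree $n$.

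\subsection{Structure of the paper}
Section~\ref{sec:b} introduces a quantitative version of $\beta(G)$, and Section~\ref{sec:red} contains the two reduction steps. The information that we need on simple groups is in Section~\ref{sec:simple}. Theorem~\ref{general} and Corollary~\ref{abelian} are proved in Section~\ref{sec:general}, and Theorem~\ref{sym} in Section~\ref{sec:sym}. All groups are finite, and implied constants are absolute unless indicated otherwise.

\section{A quantitative Noether number}\label{sec:b}

For an abelian group $E$, the \emph{Davenport constant} $\Dav(E)$ is the least $d$ such that every sequence of $d$ elements of $E$ has a non-empty subsequence with trivial product. It equals $\beta(E)$ by~\cite{Schmid}. A theorem of van Emde Boas and Kruyswijk (see~\cite[Theorem~1.1]{AGP}) gives
\begin{equation}\label{dav}
\Dav(E)\le\meo(E)(1+\log|E|).
\end{equation}

\begin{notation}
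For a function $\mu:G^D\to\mathbb C$, let $\|\mu\|$ be the maximum of $|\mu|$. Given $S\subseteq\{1,\dots,D\}$, $h\in G$ and $g\in G^D$, let $h_Sg$ be obtained from $g$ by multiplying the coordinates in $S$ on the left by $h$. For $K\le G$ put
\[
(A^K_S\mu)(g)=\frac1{|K|}\sum_{h\in K}\mu(h_Sg),\qquad A_S=A_S^G.
\]
These operators do not increase the norm. A pair $(D,\rho)$ of positive integers is \emph{admissible} for $G$ if, for every $\mu:G^D\to\mathbb C$, there is a non-empty $S$ with $\|A_S\mu\|\ge e^{-\rho|S|}\|\mu\|$. We write $b(G)$ for the least value of $D\rho$ over all admissible pairs.
\end{notation}

Part~(i) of the next lemma uses Fogarty's proof~\cite{Fogarty} of Noether's bound. Parts~(iii) and~(iv) imitate Schmid's inequalities for $\beta$.

\begin{lemma}\label{basic}
Let $G$ be a group.
\begin{enumerate}
\item[(i)] $\beta(G)\le b(G)\le|G|^2$.
\item[(ii)] If $D\ge2b(G)$, then for every $\mu:G^D\to\mathbb C$ there is a set $S$ with $|S|\ge D/2$ and $\|A_S\mu\|\ge e^{-D}\|\mu\|$.
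\item[(iii)] If $K$ is a section of $G$, then $b(K)\le b(G)$.
\item[(iv)] If $N\unlhd G$, then $b(G)\le32\,b(N)\,b(G/N)$.
\item[(v)] If $G$ is abelian, then $b(G)\le4\meo(G)(1+\log|G|)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Index $|G|$ coordinates by the elements $t\in G$. For $g\in G^{|G|}$, $h\in G$ and $S\subseteq G$, let $g^{S,h}$ be obtained by replacing $g_t$ with $ht^{-1}g_t$ for each $t\in S$. Then $\sum_S(-1)^{|S|}\mu(g^{S,h})=0$, because the terms for $S$ and $S\mathbin{\triangle}\{h\}$ cancel. Averaging over $h$ gives $\|\mu\|\le\sum_{S\ne\emptyset}\|A_S\mu\|$. So $(|G|,|G|)$ is admissible.

Now let $(D,\rho)$ be admissible, and let $I$ be the ideal of $\mathbb C[V]$ generated by the homogeneous invariants of positive degree. Let $\lambda$ be a linear functional vanishing on $I$, and let $x_1,\dots,x_D$ be linear forms. The function $\mu(g)=\lambda(\prod_tg_tx_t)$ has $A_S\mu=0$ for all $S\ne\emptyset$, and hence $\mu=0$. Thus $I$ contains all forms of degree $D$, and so it is generated by invariants of degree at most $D$. By Hilbert's argument these invariants generate $\mathbb C[V]^G$.

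(ii) We first show that $(b(G),1)$ is admissible. Write $b(G)=D_0\rho$ with $(D_0,\rho)$ admissible, and divide $D_0\rho$ coordinates into $D_0$ blocks of size $\rho$. Given $\mu$, take a point $g$ at which $|\mu|$ is largest. Define a function on $G^{D_0}$ by multiplying the $j$th block of $g$ on the left by the $j$th variable and evaluating $\mu$. Applying admissibility to this function proves the claim.

Now let $\mu$ be defined on $G^D$. Suppose that disjoint sets $S_1,\dots,S_j$ have been chosen, and put $\mu_j=A_{S_j}\cdots A_{S_1}\mu$. If at least $b(G)$ coordinates are unused, select $b(G)$ of them and freeze all other coordinates at a point where $|\mu_j|$ is largest. We obtain a non-empty $S_{j+1}$ with $\|\mu_{j+1}\|\ge e^{-|S_{j+1}|}\|\mu_j\|$. When the process stops, $S=S_1\cup\dots\cup S_j$ has size at least $D/2$, and $\|\mu_j\|\ge e^{-D}\|\mu\|$. The result follows because $\mu_j=A_{S_j}\cdots A_{S_1}A_S\mu$.

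(iii) For a quotient, inflate $\mu$ to $G^D$. For a subgroup $K$, extend $\mu:K^D\to\mathbb C$ by zero to a function $\mu'$ on $G^D$, and note that $\|A_S\mu'\|=\|A_S^K\mu\|/|G:K|$ for $S\ne\emptyset$.

(iv) Put $b_1=b(N)$, $b_2=b(G/N)$ and $D=4b_1b_2$, and divide the coordinates into $2b_2$ blocks of size $2b_1$. Apply~(ii) for $N$ to each block in turn, on the coset of $N^{2b_1}$ through a point of maximum modulus. This gives disjoint sets $S_1,\dots,S_{2b_2}$, each of size at least $b_1$, such that $\mu'=\prod_jA^N_{S_j}\mu$ has norm at least $e^{-D}\|\mu\|$.

Let $|\mu'|$ be largest at $g$. Multiplying the coordinates of $g$ in $S_j$ by $h_j$ and evaluating $\mu'$ defines a function of $(Nh_j)_j\in(G/N)^{2b_2}$. By~(ii) for $G/N$, there is a union $S$ of at least $b_2$ of the sets $S_j$ with $\|A_S\mu'\|\ge e^{-2D}\|\mu\|$. Since $N$ is normal, $A_S$ commutes with each $A^N_{S_j}$, and so $\|A_S\mu\|\ge\|A_S\mu'\|$. As $|S|\ge D/4$, the pair $(D,8)$ is admissible.

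(v) Let $D=2\Dav(G)$. The Fourier coefficient of $\mu$ at some character $(\chi_1,\dots,\chi_D)$ has modulus at least $|G|^{-D}\|\mu\|$. Repeatedly removing subsequences with trivial product, we find $S$ with $|S|\ge D/2$ and $\prod_{t\in S}\chi_t=1$. Then $A_S\mu$ has the same coefficient at this character. So $(D,1+\lfloor2\log|G|\rfloor)$ is admissible, and we apply~\eqref{dav}.
\end{proof}

\section{Reduction to smaller sections}\label{sec:red}

The norm of a symmetric $N$-linear form $\Lambda$ on a finite-dimensional complex Hilbert space is the maximum of $|\Lambda(w_1,\dots,w_N)|$ over unit vectors. By Banach's theorem~\cite{Banach}, the maximum is attained with $w_1=\dots=w_N$. We write $v^j$ for $j$ arguments equal to $v$. The following is a polarization estimate of the kind studied by Harris~\cite{Harris}. It matters that the dimension does not appear.

\begin{lemma}\label{polar}
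If $\|\Lambda\|=1$ and $v,w_1,\dots,w_k$ are unit vectors, where $k\le N$, then
\[
|\Lambda(w_1,\dots,w_k,v^{N-k})|\le\prod_{i=1}^k\Big(|\langle w_i,v\rangle|+\sqrt{ek/N}\Big).
\]
\end{lemma}

\begin{proof}
Let $u\perp v$ be a unit vector and let $1\le j\le k$. The polynomial $z\mapsto\Lambda((v+zu)^N)$ has modulus at most $(1+j/N)^{N/2}\le e^{j/2}$ on the circle $|z|^2=j/N$. Cauchy's estimate and the inequality $\binom Nj\ge(N/j)^j$ give $|\Lambda(u^j,v^{N-j})|\le(ej/N)^{j/2}$. By Banach's theorem on $v^\perp$, the same bound holds for $\Lambda(u_1,\dots,u_j,v^{N-j})$ whenever the $u_i\in v^\perp$ have norm at most $1$. Now write $w_i=\langle w_i,v\rangle v+u_i$ and expand.
\end{proof}

\begin{proposition}\label{peak}
Let $W$ be a finite-dimensional unitary $G$-module, let $0<\delta<1$ and let $B$ be a positive integer. Suppose that, for every unit vector $v\in W$, the set
\[
X_v=\{g\in G\mid|\langle gv,v\rangle|\ge1-\delta\}
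\]
satisfies $b(\langle X_v\rangle)\le B$. Put $s=\lceil2\delta^{-1}(3+\log|G|)\rceil$, and let $\Lambda$ be a symmetric $N$-linear form on $W$ with $N\ge100Bs/\delta^2$. Then there are an integer $k\ge B$ and unit vectors $w_1,\dots,w_N$ with
\[
\bigg|\frac1{|G|}\sum_{g\in G}\Lambda(gw_1,\dots,gw_k,w_{k+1},\dots,w_N)\bigg|\ge\frac{e^{-2B}}{2|G|}\|\Lambda\|.
\]
\end{proposition}

\begin{proof}
We may assume that $\|\Lambda\|=1=\Lambda(v^N)$ for a unit vector $v$. Put $K=\langle X_v\rangle$ and define $\nu$ on $K^{2B}$ by
\[
\nu(h_1,\dots,h_{2B})=\Lambda((h_1v)^s,\dots,(h_{2B}v)^s,v^{N-2Bs}).
\]
As $\|\nu\|=1$, Lemma~\ref{basic}(ii) gives $S$ and $h\in K^{2B}$ with $|S|\ge B$ and $|A_S^K\nu(h)|\ge e^{-2B}$. Let $w_1,\dots,w_N$ be the arguments displayed above, listed so that the $k=s|S|$ arguments $h_iv$ with $i\in S$ come first.

The elements of $K$ contribute at least $e^{-2B}/|G|$, in modulus, to the average over $G$. If $g\notin K$, then $gh_i\notin X_v$ for every $i$. Since $\sqrt{2eBs/N}\le\delta/4$, Lemma~\ref{polar} bounds the term belonging to $g$ by
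\[
(1-3\delta/4)^{sB}(1+\delta/4)^{sB}\le e^{-\delta sB/2}\le\frac{e^{-2B}}{2|G|}.\qedhere
\]
\end{proof}

\begin{notation}
The \emph{length} of an element with respect to a set $X$ is its length as a word in $X\cup X^{-1}$. Let $E$ be an abelian group and let $\cU\subseteq E$. A \emph{$(\cU,z)$-supply} is a family $(\chi_{\tau,j})$ of linear characters of $E$, indexed by $\tau\in\cU$ and $1\le j\le z$, such that $\chi_{\tau,j}(\tau)\ne1$. A \emph{subproduct} is the product of a non-empty subfamily.
\end{notation}

The product of a uniformly random subfamily is non-trivial on a given $\tau\in\cU$ with probability at least $1/2$. This has the following consequence.

\begin{lemma}\label{half}
If $\cU\ne\emptyset$, then every $(\cU,z)$-supply has a subproduct that is non-trivial on at least half of the elements of $\cU$.
\end{lemma}

Both of our theorems rest on the next proposition.

\begin{proposition}\label{reduction}
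Let $\cT\subseteq G\setminus\{1\}$ be closed under conjugation, and let $B\ge1$ and $Z>\max\{1,|\cT|,\log|G|\}$ be integers. Suppose that every subgroup $L$ generated by a subset of $\cT$ satisfies one of the following.
\begin{enumerate}
\item[(a)] $b(N_G(L)/L)\le B$.
\item[(b)] There are an abelian subgroup $E\le G$, a set $\cU\subseteq(E\cap\cT)\setminus L$ and a set $\Sigma$ of linear characters of $E$ such that
\begin{enumerate}
\item[(b1)] every $(\cU,Z)$-supply has a subproduct in $\Sigma$;
\item[(b2)] for every $X\subseteq G$ with $b(\langle X\rangle)>B$, there is a subgroup $H$, all of whose elements have length at most $Z$ with respect to $X$, that fixes no line in any of the modules $\Ind_E^G\chi$ with $\chi\in\Sigma$.
\end{enumerate}
\end{enumerate}
Then $b(G)\le Z^{O(1)}B$.
\end{proposition}

\begin{proof}
By Lemma~\ref{basic}(i) we may assume that $B\le|G|^2$. Put $\delta=1/(32Z^2)$, and let $N$ be the least integer allowed in Proposition~\ref{peak}. Thus $4B\le N\le Z^{O(1)}B$. Put
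\[
Q=ZN,\qquad D=4QZ(Z+2),\qquad\gamma=20Z.
\]
Let $\mu:G^D\to\mathbb C$ have norm $1$. It suffices to find $S$ with $|S|\ge B$ and $\|A_S\mu\|\ge\exp(-Z^{O(1)}B)$.

Let $G$ act on the polynomial ring in variables $x_{t,g}$, for $1\le t\le D$ and $g\in G$, by $hx_{t,g}=x_{t,hg}$. Define a linear functional $\lambda$ by $\lambda(\prod_{t=1}^Dx_{t,g_t})=\mu(g_1,\dots,g_D)$, with $\lambda=0$ on all other monomials. Write $\overline f$ for the average of $f$ over $G$, and $\|f\|_1$ for the sum of the moduli of its coefficients. If all monomials of $f$ have degree at least $B$, then $|\lambda(\overline ff')|\le\|f\|_1\|f'\|_1\max_{|S|\ge B}\|A_S\mu\|$, as one checks on monomials. So we need such an $f$, and an $f'$, with
\begin{equation}\label{goal}
|\lambda(\overline ff')|\ge\exp(-Z^{O(1)}B),\qquad\|f\|_1\|f'\|_1\le\exp(Z^{O(1)}B).
\end{equation}

A \emph{factor with label $1$} is a variable. A \emph{factor with label $\tau\in\cT$} is a linear form $(\tau-1)x$, where $x$ is a variable. Applying $g\in G$ to a factor gives a factor with the conjugate label. Among all products $F$ of $D$ labelled factors, choose one that maximizes
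\[
|\lambda(F)|\exp\Big(-\frac\gamma Q\sum_\tau n_\tau^2\Big),
\]
where $n_\tau$ is the number of factors with label $\tau$. Comparison with a product of variables gives
\begin{equation}\label{lower}
|\lambda(F)|\ge\exp(-\gamma D^2/Q)\ge\exp(-Z^{O(1)}B).
\end{equation}

There are at most $Z$ labels. Hence some interval $(a,a+4Q]$ with $0\le a\le4QZ$ contains none of the numbers $n_\tau$. Call a label \emph{light} if $n_\tau\le a$, and \emph{heavy} otherwise. By the choice of $D$, some label is heavy. In a sequence of at most $Q$ replacements of a heavy label by a light one, each replacement lowers $\sum n_\tau^2$ by at least $Q$. Therefore
\begin{equation}\label{exchange}
|\lambda(F')|\le e^{-\gamma j}|\lambda(F)|
\end{equation}
whenever the multiset of labels of $F'$ arises from that of $F$ by $j$ such replacements, where $0\le j\le Q$.

Every factor with label in $\cT$ is a difference of two variables. So the label $1$ is heavy, since otherwise~\eqref{exchange} would give $|\lambda(F)|\le2e^{-\gamma}|\lambda(F)|$. Let $L$ be generated by the light labels. Each $\sigma\in L$ is a product $\tau_1\cdots\tau_l$ of $l\le|G|$ light labels, and
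\[
(\sigma-1)x=\sum_i(\tau_i-1)\tau_{i+1}\cdots\tau_lx.
\]
As $|G|e^{-\gamma}<1$, it follows from~\eqref{exchange} that no element of $\cT\cap L$ is heavy. Thus the set of heavy labels is $\{1\}\cup(\cT\setminus L)$. We also see that, for $\sigma\in L$ and any factor $y$, the form $(\sigma-1)y$ is a signed sum of at most $2|G|$ factors with light labels.

\smallskip
\noindent\textsc{Case (a).}
Put $K=N_G(L)$. Since $L=\langle\cT\cap L\rangle$, this is the stabilizer of the set of heavy labels. A \emph{block} is a product containing exactly one factor for each heavy label, and no others. The group $K$ maps blocks to blocks. Write $F=F_1\cdots F_{4B}u$, where the $F_i$ are blocks, and define $\nu$ on $K^{4B}$ by
\[
\nu(h)=\lambda\Big(u\prod_ih_iF_i\Big)\Big/\lambda(F).
\]
Let $P_i$ be the operator that averages the $i$th variable over its coset $h_iL=Lh_i$.

For a block $F_0$ and $\sigma\in L$, expand $\sigma F_0-F_0$ by writing $\sigma y=y+(\sigma-1)y$ for each factor $y$. In each resulting term at least one heavy label has been replaced by a light one. As $4BZ\le Q$, we may apply~\eqref{exchange} to obtain, for every set $J$,
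\[
\Big\|\prod_{i\in J}(1-P_i)\nu\Big\|\le\big((1+2|G|e^{-\gamma})^Z-1\big)^{|J|}\le16^{-|J|}.
\]
Now $\nu(1,\dots,1)=1$ and $\nu=\sum_J\prod_{i\in J}(1-P_i)\prod_{i\notin J}P_i\nu$. The norms of the terms with $|J|>2B$ add up to at most $2^{4B}16^{-2B}\le1/2$. So some term with $|J|\le2B$ has norm at least $2^{-4B-1}$, and then
\[
\Big\|\prod_{i\notin J}P_i\nu\Big\|\ge2^{-6B-1}\ge e^{-5B}.
\]
This function depends on the variables outside $J$ only modulo $L$. Freeze the variables in $J$ at a point of maximum modulus and apply Lemma~\ref{basic}(ii) to $K/L$. Since the $P_i$ commute with the operators $A_S^K$, we obtain $S$ and $h$ with $|S|\ge B$ and $|A_S^K\nu(h)|\ge e^{-9B}$.

Put $f=\prod_{i\in S}h_iF_i$ and $f'=u\prod_{i\notin S}h_iF_i$. If $g\notin K$, then the labels of $gh_iF_i$ are distinct and at least one of them is light. Hence $|\lambda((gf)f')|\le e^{-\gamma B}|\lambda(F)|$ by~\eqref{exchange}. Consequently
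\[
|\lambda(\overline ff')|\ge\Big(\frac{e^{-9B}}{|G|}-e^{-\gamma B}\Big)|\lambda(F)|\ge\frac{e^{-9B}}{2|G|}|\lambda(F)|.
\]
Since $\|f\|_1\|f'\|_1\le2^D$, this and~\eqref{lower} prove~\eqref{goal}.

\smallskip
\noindent\textsc{Case (b).}
The labels in $\cU$ are heavy. So we can select from $F$ a total of $N$ disjoint groups of factors, each having $Z$ factors with label $\tau$ for every $\tau\in\cU$. Decompose each selected factor into its $E$-isotypic components. There are at most $|G|$ components, each with $\|\cdot\|_1\le2$, and the $\chi$-component of $(\tau-1)x$ is zero if $\chi(\tau)=1$. We can therefore replace each selected factor by one of its components so that the new product $F'$ has $|\lambda(F')|\ge|G|^{-D}|\lambda(F)|$.

The characters occurring in each group form a $(\cU,Z)$-supply. By~(b1), we have $F'=f_1\cdots f_Nu$, where $f_i$ is a non-empty product of components from the $i$th group, and $E$ acts on $f_i$ by a character $\chi_i\in\Sigma$. Let $W=\bigoplus_i\Ind_E^G\chi_i$, with its standard unitary structure. Let $\phi$ be the $G$-homomorphism that sends the standard generator of the $i$th summand to $f_i$. For a unit vector $w$, the polynomial $\phi(w)$ has no constant term, and
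\[
\|\phi(w)\|_1\le(N|G|)^{1/2}2^{Z^2}\le\exp(Z^{O(1)}).
\]
The symmetric form $\Lambda(w_1,\dots,w_N)=\lambda(\phi(w_1)\cdots\phi(w_N)u)$ has norm at least $|\lambda(F')|$.

We claim that $b(\langle X_v\rangle)\le B$ for each unit vector $v\in W$. If not, let $H$ be given by~(b2) for $X=X_v$, and let $P$ be the orthogonal projection onto $\mathbb Cv$. For $g\in X_v$ we have, in the operator norm,
\[
\|gPg^{-1}-P\|=(1-|\langle gv,v\rangle|^2)^{1/2}\le\sqrt{2\delta}=\frac1{4Z}.
\]
Hence the average of $hPh^{-1}$ over $H$ lies within $1/4$ of $P$. This average is self-adjoint and commutes with $H$. It has exactly one eigenvalue greater than $1/2$, counted with multiplicity. So $H$ fixes a line in $W$, and therefore in one of its summands, contrary to~(b2).

Proposition~\ref{peak} now gives~\eqref{goal}, with $f=\phi(w_1)\cdots\phi(w_k)$ and $f'=\phi(w_{k+1})\cdots\phi(w_N)u$.
\end{proof}

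\section{Diameters and characters of non-abelian simple groups}\label{sec:simple}

\begin{notation}
For a group $G$ put $t(G)=\log\log(16|G|)$ and $M(G)=\meo(G)\log(16|G|)$. Neither quantity increases on passing to a section. We write $\diam(G)$ for the largest length of an element of $G$ with respect to any generating set.
\end{notation}

Let $T$ be a simple classical group over $\mathbb F_q$ whose natural module has dimension $d\ge100$, and put $k=\lfloor d/5\rfloor$. Then $T$ contains a copy of $\SL_{2k}(q)$, inside a Levi subgroup, whose transvections $\tau$ satisfy $\rk(\tau-1)\le2$ on the natural module. This subgroup has an element of order $(q^{2k}-1)/(q-1)$. Also, every simple group of Lie type over $\mathbb F_q$ has a section $\PSL_2(q)$ or ${}^2\mathrm B_2(q)$. Hence, for $T$ of Lie type of rank $r$,
\begin{equation}\label{qr}
q^r\le\meo(T)^{O(1)}.
\end{equation}

We use the following two diameter bounds.

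\begin{theorem}[{\cite[Corollary~1.2]{HS} and~\cite[Theorem~1.1]{HMPQ}}]\label{diams}
A transitive group of degree $n\ge3$ has diameter at most $\exp(O((\log n)^4\log\log n))$. A simple group of Lie type of rank $r\ge2$ over $\mathbb F_q$ has diameter at most $q^{O(r(\log r)^2)}$.
\end{theorem}

The next two lemmas follow the method of~\cite{BS}. A stronger general estimate than Lemma~\ref{diamall} can be found in~\cite{EMST}.

\begin{lemma}\label{comm}
Let $K=\langle X\rangle$ be a subdirect product of $P_1,\dots,P_r$, and let $T\unlhd P_1$ be non-abelian simple. Suppose that all the $P_j$, and all groups between $T$ and $P_1$, have diameter at most $\Delta$. Suppose also that, for each $j\ne1$, the image in $P_1$ of the kernel of $K\to P_j$ contains $T$. Then $K$ contains $T\times1\times\dots\times1$, and the elements of this subgroup have length at most $12r^2\Delta^2$.
\end{lemma}

\begin{proof}
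We may assume that $r\ge2$. By Schreier's lemma, each kernel is generated by elements of length at most $2\Delta+1$. So, for each $j\ne1$, every element of $T$ has a lift to $K$ of length at most $3\Delta^2$ that is trivial in coordinate $j$. Every element of $T$ is a commutator~\cite{LOST}. By induction on $i$, every element of $T$ therefore has a lift of length at most $3\cdot4^i\Delta^2$ that is trivial on any prescribed set of at most $2^i$ coordinates other than the first. Take $i=\lceil\log_2r\rceil$.
\end{proof}

\begin{lemma}\label{diamall}
Every group $G$ satisfies $\diam(G)\le M(G)^{O(t(G)^5)}$.
\end{lemma}

\begin{proof}
Write $M=M(G)$ and $t=t(G)$. A soluble group of composition length $l\ge2$ has derived length $O(\log l)$ by~\cite{Glasby}. So the soluble sections of $G$ have derived length $O(t)$.

Factor out the soluble radical, and suppose that the socle of the quotient has $s$ simple factors. The kernel of the action on these factors is soluble modulo the socle, and the image lies in $\Sym(s)$. This image has at most $s/2$ non-abelian composition factors, since each has order divisible by $4$. Iterating, we obtain a normal series of $G$ with $O(t^2)$ abelian factors and $O(t)$ factors that are direct products of non-abelian simple groups.

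An abelian factor has diameter at most $\meo(G)\log_2|G|$. A non-abelian simple section has diameter at most $M^{O(t^4)}$, by~\eqref{qr} and Theorem~\ref{diams} (in bounded rank its order is already $M^{O(1)}$). By Lemma~\ref{comm}, a bound of the same form holds for the non-abelian factors of our series. Finally, Schreier's lemma gives $\diam(K)\le4\diam(N)\diam(K/N)$ whenever $N$ is a non-trivial proper normal subgroup of $K$.
\end{proof}

For an abelian subgroup $E$ of $T$ and a linear character $\chi$ of $E$, let $d_T(\chi)$ be the logarithm of the least degree of an irreducible character of $T$ lying over $\chi$. Taking duals and tensor products shows that
\begin{equation}\label{subadd}
d_T(\chi)\le d_T(\psi)+d_T(\psi\chi)
\end{equation}
for all linear characters $\chi,\psi$ of $E$. Moreover, $e^{d_T(\chi)}$ is at least the number of $N_T(E)$-conjugates of $\chi$.

\begin{lemma}\label{simple}
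There is an absolute constant $0<c<1$ with the following property. Let $T$ be a non-abelian simple group, and put $w(T)=c\log|T|/t(T)$. Then there are an $\Aut(T)$-invariant set $\cT\subseteq T\setminus\{1\}$ and an integer $z$, with $|\cT|\le z\le M(T)^{O(1)}$, such that the following holds. For every $L\le T$ with $\log|L|<w(T)$, there are an abelian subgroup $E$ and a set $\cU\subseteq(E\cap\cT)\setminus L$ such that every $(\cU,z)$-supply has a subproduct $\chi$ with $d_T(\chi)\ge w(T)$.
\end{lemma}

\begin{proof}
Throughout, $c$ is taken sufficiently small.

\smallskip
\noindent\textsc{Case $T$ of bounded order, or of Lie type of bounded rank.}
Take $\cT=T\setminus\{1\}$ and $z=|T|$, as~\eqref{qr} allows. Choose $\tau\notin L$, and let $E=\langle\tau\rangle$ and $\cU=\{\tau\}$. By the bounds of Landazuri and Seitz~\cite{LS}, every non-trivial irreducible character of $T$ has degree at least $|T|^c$. So any member of the supply will do.

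\smallskip
\noindent\textsc{Case $T=\Alt(m)$ with $m\ge100$.}
Here $w(T)=O(cm)$. Let $\cT$ be the set of $3$-cycles, let $z=|\cT|$, and let $E$ be generated by $k=\lfloor m/3\rfloor$ disjoint $3$-cycles. At least $k/2$ of these lie outside $L$, and we take those as $\cU$. By Lemma~\ref{half}, some subproduct $\chi$ is non-trivial on at least $k/4$ of them. For any even number of our $k$ cycles, there is an element of $N_T(E)$ that inverts them and centralizes the rest. So $\chi$ has at least $2^{k/4-1}$ conjugates.

\smallskip
\noindent\textsc{Case $T$ classical of dimension $d\ge100$.}
Take $\SL_{2k}(q)\le T$ as above, so that $\log|T|=O(k^2\log q)$. Let $\cT$ consist of the $\Aut(T)$-conjugates of its transvections. Counting matrices of rank at most $2$ gives $|\cT|\le|\Out(T)|q^{O(d)}\le M(T)^{O(1)}$.

Let $E$ be the group of matrices $\left(\begin{smallmatrix}1&Y\\0&1\end{smallmatrix}\right)$, identified with the additive group of $k\times k$ matrices $Y$. Let $\cU$ consist of the rank one matrices outside $L$. Put $z=|\cT|+k\Dav(E)$, which is $M(T)^{O(1)}$ by~\eqref{dav}. Fix a non-trivial additive character $\theta$ of $\mathbb F_q$. The characters of $E$ correspond to the bilinear forms $C$ on $\mathbb F_q^k\times\mathbb F_q^k$, where the character belonging to $C$ takes the value $\theta(C(u,u'))$ at $u(u')^{\mathrm{tr}}$. Subproducts become subsums.

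If $U,U'\le\mathbb F_q^k$ have dimension at least $k/2$, then the matrices $u(u')^{\mathrm{tr}}$ with $u\in U$ and $u'\in U'$ generate a group of order at least $q^{k^2/4}>|L|$. So one of them lies in $\cU$, and hence at least $z$ forms of the supply are non-zero on $U\times U'$.

We claim that some subsum has rank greater than $k/4$. The argument is a variant of that of Flanders~\cite{Flanders}. Suppose that the claim fails, and start with $U_0=U_0'=\mathbb F_q^k$. At stage $i$, let $r_i$ be the largest rank on $U_i\times U_i'$ of a subsum of the forms not yet discarded. Stop if $r_i=0$. Otherwise choose a subsum $C$ attaining $r_i$ with as few terms as possible, and discard these terms. There are fewer than $\Dav(E)$ of them. Let $U_{i+1}\le U_i$ and $U_{i+1}'\le U_i'$ be the left and right kernels of $C$.

Let $C'$ be a subsum of the remaining forms, of rank $r'$ on $U_{i+1}\times U_{i+1}'$. Choose $r'$-dimensional subspaces of $U_{i+1}$ and $U_{i+1}'$ that are paired non-degenerately by $C'$. Their orthogonal complements in $U_i'$ and $U_i$ are the same for $C'$ as for $C+C'$, and $C$ has rank $r_i$ on these complements. Hence, taking ranks on $U_i\times U_i'$,
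\[
2r_i\ge\rk(C')+\rk(C+C')\ge2r'+r_i.
\]
Thus $r_{i+1}\le r_i/2$. The process therefore stops within $k$ stages, at subspaces of dimension at least $k-2r_0\ge k/2$. All the remaining forms vanish on this pair of subspaces, and fewer than $z$ forms have been discarded. This contradiction proves the claim.

Finally, $N_T(E)$ contains $\SL_k(q)$ acting on one side. A form of rank greater than $k/4$ has at least $q^{(k-1)k/4}$ images under this group, and the lemma follows.
\end{proof}

\section{Proof of Theorem~\ref{general}}\label{sec:general}

By Lemma~\ref{basic}(i), it suffices to prove the following.

\begin{theorem}\label{generalb}
Every group $G$ satisfies $b(G)\le M(G)^{O(t(G)^8)}$.
\end{theorem}

\begin{proof}
Write $M=M(G)$ and $t=t(G)$. Let $K\ne1$ be a section of $G$ with trivial soluble radical and socle $N=T_1\times\dots\times T_r$, and put $w=\sum_iw(T_i)$. Since $K\le\Aut(N)$, we have $\log|K|\le2\log|N|+r\log r=O(t\log|N|)$. So there is an absolute constant $c'>0$ with
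\begin{equation}\label{progress}
w/4\ge c't^{-2}\log|K|.
\end{equation}
Let $B$ be the largest value of $b$ on a section of $K$ of order at most $e^{-w/4}|K|$. We claim that
\begin{equation}\label{step}
b(K)\le M^{O(t^5)}B.
\end{equation}

Take the sets $\cT_i\subseteq T_i$ from Lemma~\ref{simple}, making the same choice for isomorphic factors. Their union $\cT$ is closed under conjugation in $K$. By Lemma~\ref{diamall}, we can choose $Z=M^{O(t^5)}$ larger than $|\cT|$, $\log|K|$, the integers $z$ of Lemma~\ref{simple} and the diameters of all subgroups of $K$. We check the hypothesis of Proposition~\ref{reduction} for $K$.

A subgroup generated by a subset of $\cT$ has the form $L=L_1\times\dots\times L_r$ with $L_i\le T_i$. If $\log|L|\ge w/2$, then~(a) holds. Otherwise the set $I=\{i\mid\log|L_i|<w(T_i)\}$ satisfies $\sum_{i\in I}w(T_i)\ge w/2$. For $i\in I$, take $E_i$ and $\cU_i$ from Lemma~\ref{simple}. Put $E=\prod_{i\in I}E_i$ and $\cU=\bigcup_{i\in I}\cU_i$. Let $\Sigma$ consist of the characters $\chi$ of $E$ with
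\[
d(\chi):=\sum_{i\in I}d_{T_i}(\chi|_{E_i})\ge w/4.
\]

In a $(\cU,Z)$-supply, the part indexed by $\cU_i$ has a subproduct $\chi_i$ with $d_{T_i}(\chi_i|_{E_i})\ge w(T_i)$. Let $\chi$ be the product of a uniformly random subfamily of $(\chi_i)_{i\in I}$. By~\eqref{subadd}, the expectation of $d(\chi)$ is at least $\frac12\sum_{i\in I}w(T_i)\ge w/4$. Since $d(1)=0$, this proves~(b1).

For $\chi\in\Sigma$, restriction to $N$ shows that each irreducible constituent of $\Ind_E^K\chi$ has degree at least $e^{w/4}$. If $H\le K$ fixes a line in $\Ind_E^K\chi$, then it fixes a line in some constituent, and that constituent has degree at most $|K:H|$. Hence $b(H)\le B$. So~(b2) holds with $H=\langle X\rangle$, and~\eqref{step} is proved.

Starting from $G$, we now alternately factor out the soluble radical and apply~\eqref{step}. The radical has derived length $O(t)$, so by Lemma~\ref{basic}(iv) and~(v) the first operation costs a factor $M^{O(t)}$. By~\eqref{progress}, we reach the trivial group after $O(t^3)$ rounds.
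\end{proof}

\begin{proof}[Proof of Corollary~\ref{abelian}]
We may assume that $G\ne1$, so that $a\ge\meo(G)\ge2$. By a theorem of Pyber~\cite{Pyber}, $G$ has an abelian subgroup $E$ with $\log|G|=O((\log|E|)^2)$. Also $a\ge\Dav(E)\ge\log_2|E|$. Thus $t(G)$ and $\log M(G)$ are both $O(\log a)$, and Theorem~\ref{generalb} applies.
\end{proof}

\section{Proof of Theorem~\ref{sym}}\label{sec:sym}

For $\Sym(n)$, the proof of Theorem~\ref{generalb} may pay for an abelian group of large exponent in every round. In this section we arrange to pay only once.

Let $n$ be large. A quantity is \emph{negligible} if it is at most $\exp(n^{0.45}(\log n)^{O(1)})$. By Theorem~\ref{generalb}, $b(K)$ is negligible for every section $K$ of $\Sym(n)$ such that $\meo(K)$ is negligible. This covers two situations:
\begin{enumerate}
\item[(N1)] $|K|$ has at most $n^{0.45}(\log n)^{O(1)}$ prime divisors, since a prime power dividing an element order is at most $n$;
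\item[(N2)] $K$ has a faithful action of degree at most $n^{2/3}$, by Landau's theorem.
\end{enumerate}
By Lemma~\ref{basic}(iv), normal subgroups and quotients of these two kinds can be removed at the cost of a negligible factor.

Call a group \emph{small} if its order is at most $\exp(2(\log n)^2)$. Let $P$ be primitive of degree $d\le n$. By Mar\'oti's theorem~\cite{Maroti}, either $P$ is a Mathieu group, or $|P|<d^{1+\log_2d}$, or $\Alt(k)^l\le P\le\Sym(k)\wr\Sym(l)$ with $d=\binom kj^l$ for some $j$. In the last case $P$ acts faithfully on $kl$ points. It follows that
\begin{equation}\label{trich}
\text{$P$ is small, or $P\ge\Alt(d)$, or $P$ has a faithful action of degree at most $d/2$.}
\end{equation}

\subsection{Reduction to products of small primitive groups}

\begin{notation}
A group is \emph{$m$-standard} if it has the form $G=C\times\Sym(\Omega_1)\times\dots\times\Sym(\Omega_r)$, where $C$ is a direct product of small primitive groups, $|\Omega_i|\le m$ for all $i$, and the degrees of all the factors add up to at most $n$. It acts on the disjoint union of their domains. We write $a(G)$ for the number of $i$ with $|\Omega_i|>0.99m$. An orbit $R$ of a subgroup $K\le G$ is \emph{large} if $|R|>0.99m$ and the induced group $K^R$ contains $\Alt(R)$.
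\end{notation}

\begin{proposition}\label{giants}
Let $n^{1/3}\le m\le n$, and let $G$ be $m$-standard with $a=a(G)\ge1$. Then there is an $m$-standard group $G^*$ such that $a(G^*)\le15a/16$ and $b(G)/b(G^*)$ is negligible.
\end{proposition}

\begin{proof}
Let $\mathcal K$ be the class of those subgroups of $m$-standard groups that have at most $15a/16$ large orbits, and let $B$ be the maximum of $b$ on $\mathcal K$. We first show that $b(G)/B$ is negligible. Put $I=\{i\mid|\Omega_i|>0.99m\}$. We apply Proposition~\ref{reduction} with $Z=\lceil\exp((\log n)^5)\rceil$ and with $\cT$ the set of $3$-cycles in the groups $\Sym(\Omega_i)$, $i\in I$.

A subgroup $L$ generated by $3$-cycles is the product of the alternating groups on its orbits. Let $I_0$ be the set of $i\in I$ for which $L$ has an orbit $R_i\subseteq\Omega_i$ of size greater than $m/2$. Suppose that $|I_0|\ge a/2$. The group $N_G(L)$ stabilizes each $R_i$. So $N_G(L)/L$ is a section of the group obtained from $G$ by replacing $\Sym(\Omega_i)$ with $\Sym(\Omega_i\setminus R_i)\times\Sym(2)$ for $i\in I_0$. This group lies in $\mathcal K$, and~(a) holds.

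Suppose now that $I'=I\setminus I_0$ has size greater than $a/2$. For $i\in I'$, any set of more than $m/2$ points of $\Omega_i$ supports a $3$-cycle outside $L$. So we can greedily choose $\lceil m/10\rceil$ disjoint $3$-cycles outside $L$ in each such $\Omega_i$. Let $\cU$ be the set of all these cycles, let $E=\langle\cU\rangle$, and let $\Sigma$ consist of the characters that are non-trivial on at least half of $\cU$. Then~(b1) is Lemma~\ref{half}.

To check~(b2), let $K=\langle X\rangle\le G$ with $b(K)>B$. There is at most one large orbit of $K$ in each $\Omega_i$ with $i\in I$, and there are no others. Call a large orbit $R$ \emph{free} if, for every other orbit $O$, the kernel of $K$ on $O$ induces at least $\Alt(R)$ on $R$.

If $R$ is not free, then the kernel on some other orbit $O$ acts trivially on $R$, so $K^R$ is a quotient of $K^O$. Then $K^O$ is not small, and so $|O|\le m$. It is not imprimitive, since otherwise its composition factors would be sections of $\Sym(\lfloor m/2\rfloor)$. By~\eqref{trich}, $O$ is large. Hence $K$ has the same kernel on $O$ as on $R$.

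The large orbits that are not free thus fall into classes of size at least $2$, with a common kernel in each class. Deleting all but one orbit from each class leaves a faithful action of $K$ as a subgroup of an $m$-standard group. If there are $f$ free orbits, then this action has at most $f+(a-f)/2$ large orbits. As $b(K)>B$, it follows that $f>7a/8$.

Let $H$ be the product of the groups $\Alt(R)$ over the free orbits. By Lemma~\ref{comm} and Theorem~\ref{diams}, $H\le K$ and the elements of $H$ have length at most $Z$. More than three quarters of the sets $\Omega_i$ with $i\in I'$ contain a free orbit. In each of these, any $G$-conjugate of $H$ contains all but at most $0.01m$ of the chosen $3$-cycles, and so at least nine tenths of them. Therefore every conjugate of $H$ contains more than half of $\cU$. In particular, given $\chi\in\Sigma$, it contains an element of $E$ on which $\chi$ is non-trivial. By Mackey's formula, $H$ fixes no non-zero vector of $\Ind_E^G\chi$. Being perfect, it fixes no line. This proves~(b2), and so $b(G)\le Z^{O(1)}B$.

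It remains to replace a group $K\in\mathcal K$ by a standard one. Consider the orbits $O$ of $K$, outside the domain of $C$, that have size greater than $0.99m$ but are not large. If $K^O$ is primitive then, by~\eqref{trich}, we may either adjoin $K^O$ to $C$ or replace $O$ by a faithful $K^O$-set of size at most $|O|/2$. If $K^O$ is imprimitive, choose a non-trivial block system on $O$. Call its blocks \emph{fine} if they have size at most $n^{1/3}$, and \emph{coarse} otherwise.

Let $K_2$ be the kernel of $K$ on the set of all coarse blocks. Let $K_1\le K_2$ consist of the elements that stabilize every fine block and fix every point outside the fine blocks. Then $K_1$ satisfies~(N1) and $K/K_2$ satisfies~(N2). The group $K_2/K_1$ acts faithfully on the set obtained by collapsing each fine block to a point. Its orbits arising from the imprimitive groups $K^O$ have size at most $m/2$. So $K_2/K_1$ embeds in an $m$-standard group $G^*$ with $a(G^*)\le15a/16$.
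\end{proof}

After $O(\log n)$ applications of Proposition~\ref{giants} we have $a=0$, and $m$ may be replaced by $0.99m$. Starting from $\Sym(n)$ with $m=n$, we reach $m<n^{1/3}$ after $O((\log n)^2)$ applications. The product of the remaining symmetric groups then satisfies~(N1). We have proved the following.

\begin{corollary}\label{tosmall}
There is a direct product $C$ of small primitive groups, with degrees adding up to at most $n$, such that $b(\Sym(n))/b(C)$ is negligible.
\end{corollary}

\subsection{Products of small primitive groups}

Call a primitive group \emph{ordinary} if it is a subgroup of $\AGL_1(p)$ of prime degree $p$, or if it is almost simple with socle $\PSL_2(p)$ for a prime $p\ge7$. In both cases $p$ is at most the degree.

\begin{lemma}\label{rare}
The product of the factors of $C$ that are not ordinary satisfies~{\rm(N1)}.
\end{lemma}

\begin{proof}
The order of a small group has $O((\log n)^2)$ prime divisors, and at most $n^{0.45}$ factors have degree greater than $n^{0.55}$. So we need only consider non-ordinary factors $P$ of degree $d\le n^{0.55}$ whose order has a prime divisor greater than $n^{0.45}$. We use the O'Nan--Scott theorem~\cite[Chapter~4]{DM}.

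Suppose that the socle is $T^k$, with $T$ non-abelian and $k\ge2$. Then $d\ge m(T)^2$ or $d\ge|T|$. A prime $p$ dividing $|T|$ satisfies $p\le m(T)$ and $p^2<|T|$, so $p\le\sqrt d$. The other primes dividing $|P|$ divide $k!\,|\Out(T)|$ and are $O(\log|P|)$. So this case does not arise.

If $P$ is affine, then $d=p^k$ with $k\ge2$. There are at most $n^{0.3}$ such degrees, and each group $\AGL_k(p)$ contributes $O((\log n)^2)$ primes.

Finally, let $P$ be almost simple with socle $T$. As $P$ is small and has a large prime divisor, $T$ is not alternating. By~\cite[Theorem~1.1]{GMPS}, with finitely many exceptions, either $T=\PSL_k(q)$ or $\meo(P)\le m(T)^{3/4}$. The second alternative is impossible, because $m(T)^{3/4}\le d^{3/4}<n^{0.45}$. Hence $T=\PSL_k(q)$, and $q^{k-1}\le m(T)\le d$. Since $P$ is not ordinary, either $q\le\sqrt d$ or $q$ is a proper power. This leaves at most $n^{0.3}$ groups $T$, and each group $\Aut(T)$ contributes $O((\log n)^2)$ primes.
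\end{proof}

Call a group \emph{reduced of weight $r$} if it has the form $G=G_0\times T_1\times\dots\times T_r$, subject to three conditions. Each $T_i$ is $\PSL_2(p_i)$ for a prime $p_i\ge7$. The group $G_0$ is a direct product of groups, each of which is a subgroup of $\AGL_1(p)$ or a proper subgroup of $\PSL_2(p)$ for some prime $p$. The primes attached to all the factors add up to at most $n$.

By Lemma~\ref{rare}, and after removing an elementary abelian quotient of $2$-power order, we may replace $C$ by a reduced group at negligible cost.

\begin{proposition}\label{psl2}
If $G$ is reduced of weight $r\ge1$, then $b(G)\le n^{O(1)}B$, where $B$ is the maximum of $b$ over the reduced groups of weight at most $15r/16$.
\end{proposition}

\begin{proof}
We apply Proposition~\ref{reduction} with $\cT=\bigcup_i(T_i\setminus\{1\})$ and $Z=n^{O(1)}$. Let $L=\prod_iL_i$ with $L_i\le T_i$. If $L_i=T_i$ for at least $r/2$ indices, then~(a) holds. Otherwise form $\cU$ by choosing one element from each non-empty set $T_i\setminus L_i$, so that $|\cU|>r/2$. Let $E=\langle\cU\rangle$, and let $\Sigma$ consist of the characters that are non-trivial on at least half of $\cU$. Again~(b1) is Lemma~\ref{half}.

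Let $K=\langle X\rangle\le G$ with $b(K)>B$. Call $i$ \emph{free} if $K$ projects onto $T_i$, and so does the kernel of its projection to each of the other factors of $G$. Suppose that $i$ is not free. If the projection of $K$ to $T_i$ is proper, then it can be adjoined to $G_0$. If not, then $T_i$ is a quotient of another projection of $K$. A proper subgroup of $\PSL_2(p)$ is soluble or isomorphic to $\Alt(5)$. So this other projection is some $T_j$, and the two projections have the same kernel.

Deleting repeated coordinates, we embed $K$ in a reduced group of weight at most $f+(r-f)/2$, where $f$ is the number of free indices. Hence $f>7r/8$. Let $H$ be the product of the $T_i$ with $i$ free. Each factor of $G$ has order at most $n^3$, so by Lemma~\ref{comm} the elements of $H$ have length $n^{O(1)}$ with respect to $X$. The group $H$ is perfect and normal in $G$, and it contains more than half of $\cU$. So~(b2) follows from Mackey's formula as before.
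\end{proof}

\subsection{Proof of Theorem~\ref{sym}: conclusion}

We need one arithmetical fact.

\begin{lemma}\label{sieve}
If $p_1,\dots,p_s$ are primes with sum at most $n$, then
\[
\log\lcm(p_1-1,\dots,p_s-1)=o((n\log n)^{1/2}).
\]
\end{lemma}

\begin{proof}
Put $x=(n\log n)^{1/2}$ and fix $0<\epsilon<1$. At most $\epsilon n/x$ of the $p_i$ exceed $x/\epsilon$, and these contribute at most $\epsilon x$ to the logarithm. Consider the prime powers dividing $p_i-1$ for the other indices $i$. They are all less than $x/\epsilon$. The proper powers contribute $o(x)$, and the primes up to $\epsilon x$ contribute $O(\epsilon x)$ by Chebyshev's bound.

For each remaining prime $q$, there is an integer $1\le j\le\epsilon^{-2}$ such that $jq+1$ is prime. For fixed $j$, the number of primes $q\le y$ with $jq+1$ prime is $O_j(y/(\log y)^2)$, by Brun's sieve (see~\cite{HR}). So these primes contribute $O_\epsilon(x/\log x)$. As $\epsilon$ is arbitrary, the lemma follows.
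\end{proof}

\begin{proof}[Proof of Theorem~\ref{sym}]
By Corollary~\ref{tosmall}, Lemma~\ref{rare} and $O(\log n)$ applications of Proposition~\ref{psl2}, there is a reduced group $G_0$ of weight $0$ such that $b(\Sym(n))/b(G_0)$ is negligible. By Dickson's classification~\cite[Chapter~3, \S6]{Suzuki}, a proper subgroup of $\PSL_2(p)$ embeds in $\AGL_1(p)$, in a dihedral group of order $p\pm1$, or in $\Sym(5)$. We remove the factors of the last kind using~(N1).

What remains has a normal subgroup $N$ that is a direct product of cyclic groups whose orders add up to at most $n$. Thus $\meo(N)\le\meo(\Sym(n))$. The quotient by $N$ is abelian, of exponent dividing $2\lcm(p_1-1,\dots,p_s-1)$, where the $p_i$ are the attached primes. Lemma~\ref{basic}, Lemma~\ref{sieve} and Landau's theorem give
\[
\log\beta(\Sym(n))\le\log\meo(\Sym(n))+o((n\log n)^{1/2})=(1+o(1))(n\log n)^{1/2}.
\]
In the other direction, $\beta(\Sym(n))\ge\beta(\Alt(n))\ge\meo(\Alt(n))\ge\meo(\Sym(n-2))$. A last application of Landau's theorem completes the proof.
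\end{proof}

\end{document}
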